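\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ithm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Goormaghtigh's Equation via Runge's Method]{Goormaghtigh's Equation via a Uniform Version of Runge's Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Goormaghtigh's equation $(x^m-1)/(x-1)=(y^n-1)/(y-1)$, in integers $y>x>1$ and $m>n>2$, has only finitely many solutions with $\gcd(m-1,n-1)>1$. None of the four variables is fixed, and the bound is effective. It follows that only finitely many primes are repunits of length at least three in two different bases. This was previously known only under the $abc$ conjecture.
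\end{abstract}

\maketitle

\section{Introduction}

The primes $31$ and $8191$ can each be written with at least three digits, all equal to $1$, in two different bases:
\[ 31=1+2+2^2+2^3+2^4=1+5+5^2,\qquad 8191=1+2+\cdots+2^{12}=1+90+90^2. \]
A conjecture going back to Goormaghtigh \cite{goor} in 1917 asserts that no other integer has this property. In other words, the equation
\begin{equation}\label{eqn}
\frac{x^m-1}{x-1}=\frac{y^n-1}{y-1},\qquad y>x>1,\quad m>n>2,
\end{equation}
should have only the integer solutions $(x,y,m,n)=(2,5,5,3)$ and $(2,90,13,3)$. It is not known whether the number of solutions is finite. Davenport, Lewis, and Schinzel \cite{dls} proved finiteness when $m$ and $n$ are fixed, and Balasubramanian and Shorey \cite{bash} proved it when the prime factors of $xy$ are bounded.

Much of the work on \eqref{eqn} concerns the solutions with
\begin{equation}\label{gcd}
\gcd(m-1,n-1)>1.
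\end{equation}
This condition holds whenever $m$ and $n$ are odd. It therefore covers both known solutions, and every solution in which the common value in \eqref{eqn} is prime. Write $m-1=dr$ and $n-1=ds$ with $d\ge2$. Nesterenko and Shorey \cite{nesh} bounded the solutions in terms of $r$ and $s$, and Bugeaud and Shorey \cite{bush} showed that a bound on $r/s$ is enough. Bennett, Gherga, and Kreso \cite{bgk} bounded the solutions in terms of $n$. Bennett, Garbuz, and Martens \cite{bgm} found all those with $m\le50$. Each of these results restricts the exponents, and our goal is to remove the restriction.

\begin{ithm}\label{main}
There is an effectively computable absolute constant $C$ such that every solution of \eqref{eqn} with $\gcd(m-1,n-1)>1$ satisfies $\max\{x,y,m,n\}\le C$. In particular, \eqref{eqn} has only finitely many solutions with $m$ and $n$ odd.
\end{ithm}

\begin{rem}
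We have not computed $C$, and the value given by the proof would be far too large for a search. The finiteness of the set of solutions with $\gcd(m-1,n-1)=1$ remains open.
\end{rem}

For fixed $m$ and $n$, condition \eqref{gcd} makes Runge's method available on the curve \eqref{eqn}. The resulting bound for $x$ grows with the exponents, because the binomial series involved have growing denominators. The main step in our proof is a version of the method whose conclusion depends only on $d$.

\begin{ithm}\label{runge}
For each $d\ge2$ there is an effectively computable number $c(d)$ such that every solution of \eqref{eqn} with $m-1=dr$ and $n-1=ds$, where $r,s\in\Z$, satisfies $\min\{x,s\}\le c(d)$.
\end{ithm}

To prove this, we treat $1/x$, $1/y$, and $x^r/y^s$ as independent variables. As in Ridout's theorem \cite{ridout}, it is essential that the numerator and denominator of the last fraction have a special form: they absorb the denominators of the first two variables. This leaves enough room to construct an auxiliary polynomial that must vanish to high order at a solution. A discriminant argument and Roth's lemma then show that it cannot. Section \ref{prelim} collects the background, and the proof occupies Section \ref{rungesec}.

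In Section \ref{mainsec} we bound $d$ absolutely, and we bound $n$ in terms of $x$. Both bounds come from an estimate for linear forms in three logarithms that gains from the closeness to $1$ of one of the numbers, even if the others are far from $1$. Together with Theorem \ref{runge}, they reduce Theorem \ref{main} to the result of \cite{bgk}.

Following Grantham \cite{grantham}, we call a prime that occurs as the common value in \eqref{eqn} a \emph{Goormaghtigh prime}. The case of prime bases already appears in the work of Bateman and Stemmler \cite{bast}. Grantham showed that $31$ and $8191$ are the only Goormaghtigh primes below $10^{700}$. By an argument suggested by Pomerance, he also deduced from the $abc$ conjecture that there are finitely many in all. In Section \ref{primesec} we obtain this unconditionally.

\begin{ithm}\label{primes}
Only finitely many prime powers are repunits of length at least three in two different bases, and they are effectively bounded. In particular, there are only finitely many Goormaghtigh primes.
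\end{ithm}

\section{Preliminary Facts and Known Results}\label{prelim}

The height of a rational number $a/b$ in lowest terms is $h(a/b)=\log\max\{|a|,|b|\}$. Note that $|\log\alpha|\le h(\alpha)$ for positive $\alpha\in\Q$. To a solution of \eqref{eqn} we attach the rational number
\begin{equation}\label{z0}
z_0=\frac{x^m(y-1)}{y^n(x-1)}.
\end{equation}

\begin{lem}\label{basic}
Every solution of \eqref{eqn} satisfies
\begin{enumerate}[(i)]
\item $x^{m-1}<y^{n-1}<2x^{m-1}$;
\item $0<z_0-1<y^{-(n-1)}$;
\item $(n-1)\log y\le h(z_0)\le(n+1)\log y$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be the common value in \eqref{eqn}. Then (i) follows from
\[ 1<\frac{N}{y^{n-1}}=\sum_{i=0}^{n-1}y^{-i}<\sum_{i=0}^{m-1}x^{-i}=\frac{N}{x^{m-1}}<2. \]
For (ii), observe that
\[ \frac{x^m}{x-1}-\frac{y^n}{y-1}=\frac1{x-1}-\frac1{y-1} \]
lies strictly between $0$ and $1$, and divide by $y^n/(y-1)$. By (ii), the denominator of $z_0$ exceeds $y^{n-1}$. By (i), its numerator is at most $x^m(y-1)<y^{n+1}$. This gives (iii).
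\end{proof}

The case of bounded $n$ is settled by the following theorem.

\begin{thm}[Bennett, Gherga, and Kreso \cite{bgk}]\label{bgk}
For each $n\ge3$, the solutions of \eqref{eqn} with $\gcd(m-1,n-1)>1$ have $\max\{x,y,m\}$ bounded by an effectively computable number depending only on $n$.
\end{thm}

We will use the general theory of linear forms in logarithms once, in the following form.

\begin{thm}[Baker and W\"ustholz \cite{bw}]\label{baker}
Let $\alpha_1,\alpha_2,\alpha_3$ be positive rationals, and let $b_1,b_2,b_3$ be integers of absolute value at most $B$, where $B\ge3$. If $\Lambda=\sum b_i\log\alpha_i$ is nonzero, then
\[ \log|\Lambda|\ge-c_0\log B\prod_{i=1}^3\max\{1,h(\alpha_i)\}, \]
where $c_0$ is an effectively computable absolute constant.
\end{thm}

For a polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients, so that $\|PQ\|\le\|P\|\,\|Q\|$. If $Q$ divides $P\ne0$ in $\Z[t_1,\dots,t_k]$, then Mahler's inequalities \cite{mahler} give
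\begin{equation}\label{factor}
\|Q\|\le 2^{\deg_{t_1}Q+\cdots+\deg_{t_k}Q}\,\|P\|.
\end{equation}
We also recall Siegel's lemma \cite[\S2.9]{bg}. A system of $I$ homogeneous linear equations in $J>I$ unknowns, with integer coefficients of absolute value at most $B$, where $B\ge1$, has a nonzero integer solution with entries of absolute value at most $(JB)^{I/(J-I)}$.

Suppose that a positive weight is assigned to each variable. The \emph{order} of a holomorphic function at a point is then the least weight of a monomial occurring in its Taylor expansion there. The order of a product is the sum of the orders, and the order of a sum is at least their minimum.

\begin{thm}[Roth's Lemma {\cite[Lemma 6.3.7]{bg}}]\label{roth}
Let $R\in\Z[u,z]$ be nonzero, with $\deg_uR\le d_1$ and $\deg_zR\le d_2$ for positive integers $d_1,d_2$. Let $(\xi_1,\xi_2)\in\Q^2$ and $0<\sigma\le1/2$. Assume that $d_2/d_1\le\sigma$ and
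\[ \min\{d_1h(\xi_1),d_2h(\xi_2)\}\ge\sigma^{-1}(\log\|R\|+8d_1). \]
Then the order of $R$ at $(\xi_1,\xi_2)$ for the weights $(1/d_1,1/d_2)$ is at most $4\sqrt\sigma$.
\end{thm}

\section{Runge's Method and Theorem \ref{runge}}\label{rungesec}

Fix $d\ge2$. In this section $C_1,C_2,\dots$ and all implied constants are effectively computable and depend only on $d$. Given a solution of \eqref{eqn} with $m-1=dr$ and $n-1=ds$, we have $r>s$, and we put
\[ X=x^r,\qquad Y=y^s,\qquad u_0=1/x,\qquad v_0=1/y,\qquad w_0=z_0^{1/d}. \]
Let
\[ f(u,v)=(1-u)^{1/d}(1-v)^{-1/d},\qquad |u|,|v|<1, \]
be the branch with $f(0,0)=1$. By \eqref{z0} and Lemma \ref{basic},
\begin{equation}\label{approx}
X<Y<2X,\qquad X/Y=w_0f(u_0,v_0),\qquad 0<w_0-1<Y^{-d}<X^{-2}.
\end{equation}
We will also need the fact that
\begin{equation}\label{binom}
(1-d^2t)^{a/d}\in\Z[[t]]\qquad\text{for all }a\in\Z.
\end{equation}
Indeed, $\binom{a/d}{k}$ is integral at every prime not dividing $d$, its denominator divides $d^kk!$, and each prime divides $k!$ at most $k$ times.

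\subsection{The auxiliary polynomial}

\begin{lem}\label{aux}
Let $r\ge s\ge20$. There is a nonzero polynomial
\[ P(u,v,\xi)=\sum_{a=0}^9P_a(u,v)\xi^a\in\Z[u,v,\xi] \]
with the following properties.
\begin{enumerate}[(i)]
\item $\deg_uP_a\le ar$ and $\deg_vP_a\le(9-a)s$ for each $a$.
\item The function $F(u,v,w)=P(u,v,wf(u,v))$ has order at least $10$ at $(0,0,1)$ for the weights $(1/r,1/s,2)$.
\item $\|P\|\le e^{C_1r}$.
\item The greatest common divisor of $P_0,\dots,P_9$ in $\Q[u,v]$ is a monomial.
\end{enumerate}
\end{lem}

\begin{proof}
Regard the coefficients allowed by (i) as unknowns. Their number is $O(r^2)$, and it is at least
\[ rs\sum_{a=0}^9a(9-a)=120rs. \]
Write
\[ F=\sum_{i,j\ge0}\sum_{k=0}^9F_{ijk}u^iv^j(w-1)^k. \]
Condition (ii) says that $F_{ijk}=0$ whenever $i/r+j/s<10-2k$. For each $k\le4$, the unit squares with lower left corners at these points $(i,j)$ lie in a triangle of area $\frac12rs(10-2k+1/r+1/s)^2$. The number of equations is therefore at most
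\[ \tfrac12rs\,(10.1^2+8.1^2+6.1^2+4.1^2+2.1^2)<114rs. \]

Now $F_{ijk}$ is the coefficient of $u^iv^j$ in $\sum_a\binom akP_af^a$. By Cauchy's inequality on $|u|=|v|=1/2$, the coefficient of $u^iv^j$ in $f^a$ is $O(2^{i+j})$. By \eqref{binom}, it becomes an integer on multiplication by $d^{2(i+j)}$. Since only $i+j<20r$ occurs, our equations can be written with integer coefficients of size $e^{O(r)}$. Siegel's lemma, with exponent at most $114/6$, gives a nonzero $P$ satisfying (i), (ii), and (iii).

Let $g\in\Z[u,v]$ be a primitive greatest common divisor of the $P_a$, with degrees $k_1$ in $u$ and $k_2$ in $v$. We replace $P$ by $u^{k_1}v^{k_2}P/g$, which satisfies (iv). The degrees in (i) do not change. The order of $g$ at the origin is at most $k_1/r+k_2/s$, so (ii) is preserved. Finally, (iii) holds with a larger constant by \eqref{factor}.
\end{proof}

The degree conditions in (i) are chosen so that $Y^9P(u_0,v_0,X/Y)$ is an integer, while (ii) makes this integer small. The same reasoning applies to many derivatives.

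\begin{lem}\label{vanish}
Suppose that $s\ge20$ and $x\ge C_2$, for a suitable $C_2$. Then $G(u,v)=F(u,v,w_0)$ has order at least $1/5$ at $(u_0,v_0)$ for the weights $(1/r,1/s)$.
\end{lem}

\begin{proof}
We may assume that $x\ge\max\{8^{20},d^2\}$. Introduce local coordinates $U,V$ by
\[ u=u_0+d^2(1-u_0)U,\qquad v=v_0+d^2(1-v_0)V. \]
Then $xu\in\Z[U]$ and $yv\in\Z[V]$. Moreover $1-u=(1-u_0)(1-d^2U)$, and similarly for $v$. Hence \eqref{approx} gives
\[ Y^9G=\sum_{a=0}^9x^{ar}y^{(9-a)s}P_a(u,v)\,(1-d^2U)^{a/d}(1-d^2V)^{-a/d}. \]
By Lemma \ref{aux}(i) and \eqref{binom}, this series belongs to $\Z[[U,V]]$.

We estimate it on the polydisc $|U|\le x^{-2}$, $|V|\le y^{-2}$, on which $|u|\le2/x$ and $|v|\le2/y$. Lemma \ref{aux}(iii) and Cauchy's inequality give $|F_{ijk}|\le e^{C_3r}2^{i+j}$. Also $8/x\le x^{-19/20}$ and $8/y\le y^{-19/20}$. Using \eqref{approx}, we find that
\begin{align*}
|F_{ijk}u^iv^j(w_0-1)^k|&\le e^{C_3r}2^{-i-j}(8/x)^i(8/y)^jX^{-2k}\\
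&\le e^{C_3r}2^{-i-j}X^{-\frac{19}{20}(i/r+j/s+2k)}.
\end{align*}
Only terms with $i/r+j/s+2k\ge10$ occur. Thus $|G|\le40e^{C_3r}X^{-19/2}$, and so $|Y^9G|\le e^{C_4r}X^{-1/2}$ on the polydisc.

If $i/r+j/s<1/5$, it follows that the coefficient of $U^iV^j$ in $Y^9G$ has absolute value at most
\[ e^{C_4r}X^{-1/2}x^{2i}y^{2j}\le e^{C_4r}X^{-1/2}Y^{2/5}\le2\bigl(e^{C_4}x^{-1/10}\bigr)^r. \]
This is less than $1$ once $C_2$ is large enough. The coefficient is an integer, so it is zero.
\end{proof}

\subsection{A zero estimate}

Roth's lemma in three variables would require $r/s$ to be large, and we have no such information. For an irreducible polynomial we can avoid this requirement by eliminating $v$.

\begin{lem}\label{zero}
Let $B$ be a positive integer and let $0<\varepsilon\le1$. There is an effectively computable $c=c(B,\varepsilon)$ with the following property. Let $r\ge s\ge c$ be integers, and let $(u_0,v_0,z_0)$ be any point of $\Q^3$ with $h(u_0)\ge c$ and $h(z_0)\ge cr$. Suppose that $\Psi\in\Z[u,v,z]$ is irreducible over $\Q$ and satisfies
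\[ \deg_u\Psi\le Br,\qquad\deg_v\Psi\le Bs,\qquad\deg_z\Psi\le B,\qquad\log\|\Psi\|\le Br. \]
Then $\Psi$ has order less than $\varepsilon$ at $(u_0,v_0,z_0)$ for the weights $(1/r,1/s,1)$.
\end{lem}

\begin{proof}
Write $\ord$ for this order, and suppose that $\ord\Psi\ge\varepsilon$. Let $k=\deg_v\Psi$. If $k=0$, put $R=\Psi$ and $l=1$. Otherwise put
\[ R=\Res_v(\Psi,\partial_v\Psi),\qquad l=2k-1. \]
Since $\Psi$ is irreducible, $R$ is a nonzero element of $\Z[u,z]$. When $k\ge1$ it is an $l\times l$ Sylvester determinant, and $\|\partial_v\Psi\|\le Bs\,e^{Br}\le e^{2Br}$. So in both cases
\begin{equation}\label{Rsize}
\deg_uR\le Blr,\qquad\deg_zR\le Bl,\qquad\log\|R\|\le2Blr.
\end{equation}

We claim that, provided $c\ge2/\varepsilon$,
\begin{equation}\label{Rord}
\ord R\ge\frac{\varepsilon^2l}{16B}.
\end{equation}
This is clear for $k=0$, so let $k\ge1$. The resultant is invariant under translation of $v$, and we compute it using $t=v-v_0$. The rows of the Sylvester matrix list the coefficients of $1,t,\dots,t^{l-1}$ in certain polynomials $t^i\Psi$ and $t^i\partial_v\Psi$. Each of these polynomials has order at least $\varepsilon-1/s$. The entries in the column of $t^j$ therefore have order at least $\varepsilon-(j+1)/s$. This is at least $\varepsilon/2$ in the first $\min\{l,\lfloor\varepsilon s/2\rfloor\}$ columns. As $l\le2Bs$ and $\lfloor\varepsilon s/2\rfloor\ge\varepsilon s/4$, there are at least $\varepsilon l/(8B)$ such columns. All other entries have nonnegative order, and \eqref{Rord} follows.

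Now take $d_1=Blr$ and $d_2=Bl$. By \eqref{Rord}, the order of $R$ at $(u_0,z_0)$ for the weights $(1/d_1,1/d_2)$ is at least $\varepsilon^2/(16B^2)$. Choose $\sigma>0$ with $4\sqrt\sigma<\varepsilon^2/(16B^2)$, and let $c=\max\{2/\varepsilon,10/\sigma\}$. Then $d_2/d_1=1/r\le\sigma$, and by \eqref{Rsize},
\[ \min\{d_1h(u_0),d_2h(z_0)\}\ge cBlr\ge\sigma^{-1}(\log\|R\|+8d_1). \]
This contradicts Theorem \ref{roth}.
\end{proof}

\begin{rem}
Irreducibility cannot be dropped. If $r=2s$ and $u_0=2v_0$, then $(u-2v)^s$ has order $1/2$. Property (iv) in Lemma \ref{aux} serves to exclude factors of this kind.
\end{rem}

\subsection{Proof of Theorem \ref{runge}}

Assume that $s\ge20$ and $x\ge C_2$, and let $P$ be as in Lemma \ref{aux}. Taking the product over the $d$th roots of unity, we can write
\[ \prod_{\zeta^d=1}P(u,v,\zeta\xi)=\sum_{a=0}^9Q_a(u,v)\xi^{da}, \]
with $Q_a\in\Z[u,v]$ not all zero. By Lemma \ref{aux}(iv) and Gauss's lemma over $\mathbb C[u,v]$, the greatest common divisor of the $Q_a$ is a monomial. Define
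\[ \Phi(u,v,z)=\sum_{a=0}^9Q_a(u,v)(1-u)^a(1-v)^{9-a}z^a. \]
This is a nonzero integer polynomial with
\[ \deg_u\Phi\le10dr,\qquad\deg_v\Phi\le10ds,\qquad\deg_z\Phi\le9,\qquad\log\|\Phi\|=O(r). \]
It satisfies
\[ \Phi(u,v,z_0)=(1-v)^9\prod_{\zeta^d=1}P(u,v,\zeta w_0f(u,v)). \]
The factors on the right are holomorphic at $(u_0,v_0)$, and the one with $\zeta=1$ is $G$. Since $z-z_0$ divides $\Phi(u,v,z)-\Phi(u,v,z_0)$, Lemma \ref{vanish} shows that $\Phi$ has order at least $1/5$ at $(u_0,v_0,z_0)$ for the weights $(1/r,1/s,1)$.

Factor $\Phi$ as a constant times a product of primitive irreducible integer polynomials. A factor that does not involve $z$ divides every $Q_a(1-u)^a(1-v)^{9-a}$. Up to sign it is therefore one of $u$, $v$, $1-u$, $1-v$, and these have order $0$ at our point. At most nine factors, counted with multiplicity, involve $z$. One of them, say $\Psi$, must have order at least $1/45$.

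By \eqref{factor}, $\Psi$ satisfies the degree and size conditions of Lemma \ref{zero} with $B$ depending only on $d$. Furthermore $h(u_0)=\log x$, and Lemma \ref{basic} gives
\[ h(z_0)\ge(n-1)\log y>(m-1)\log x\ge r\log x. \]
Lemma \ref{zero} now forces $\min\{s,\log x\}<c(B,1/45)$, which proves the theorem. \qed

\section{Proof of Theorem \ref{main}}\label{mainsec}

Theorem \ref{runge} leaves two possibilities to exclude: $d$ could be large, or $x$ could be small while $n$ is large. They are dealt with by the next two theorems.

\begin{thm}\label{boundd}
For solutions of \eqref{eqn}, $\gcd(m-1,n-1)$ is bounded by an effectively computable absolute constant.
\end{thm}

\begin{thm}\label{boundn}
For solutions of \eqref{eqn}, $n$ is bounded by an effectively computable number depending only on $x$.
\end{thm}

\subsection{A linear form in three logarithms}

Shorey \cite{shorey} showed that lower bounds for linear forms in logarithms improve when all the numbers involved are close to $1$, and this principle was applied to \eqref{eqn} in \cite{bush}. In our situation $y/(y-1)$ may be much closer to $1$ than the other numbers. It plays the role of $\gamma$ in the following proposition, whose point is that the height of $\gamma$ contributes no extra factor to the bound.

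\begin{prop}\label{logs}
There is an effectively computable absolute constant $T_0$ with the following property. Let $T\ge T_0$, $K\ge1$, $q$, and $b$ be integers with
\[ T^4K\le q\le T^{20},\qquad0\le b<q,\qquad\gcd(b,q)=1. \]
Let $\alpha,\gamma,\xi$ be positive rationals with $\alpha\gamma\ne1$, and let $A,L,H$ be real numbers such that
\begin{gather*}
h(\alpha)\le A,\qquad h(\gamma)\le L,\qquad h(\xi)\le H,\qquad K\le2A,\qquad T^3A\le L\le H,\\
|\log\alpha|\le3Ae^{-A/K},\qquad|\log\gamma|\le2e^{-L}.
\end{gather*}
Then $\Lambda=\log\xi-\frac bq\log\alpha-\frac1q\log\gamma$ satisfies $|\Lambda|\ge\exp(-T^6KH)$.
\end{prop}

We use Laurent's method of interpolation determinants \cite{laurent}. Throughout the proof $T$ is assumed to exceed a sufficiently large absolute constant. Set
\begin{gather*}
S=T^4K,\qquad W=TSH,\qquad S_0=\left\lceil\frac W{TA}\right\rceil,\qquad S_1=\left\lceil\frac W{TL}\right\rceil,\\
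D_0=500KS_0,\qquad D_1=100TS_1.
\end{gather*}
The hypotheses give
\begin{equation}\label{params}
\begin{gathered}
W\le TAS_0\le2W,\qquad W\le TLS_1\le2W,\\
T\le S\le S_1\le2S_0/T^3,\qquad\max\{S_0,D_1\}\le D_0\le2000W/T.
\end{gathered}
\end{equation}
Let $\Sigma$ be the set of points
\[ (t_0,t_1,\eta)=\left(k_0+\frac{kb}q,\ k_1+\frac kq,\ \alpha^{k_0}\gamma^{k_1}\xi^k\right), \]
where $k_0,k_1,k$ are integers with $0\le k_0<2S_0$, $0\le k_1<2S_1$, and $0\le k<S$.

The first step in the proof of the next lemma adapts the zero lemma of Laurent, Mignotte, and Nesterenko \cite{lmn}. The second is a finite difference analogue of the usual Wronskian argument.

\begin{lem}\label{grid}
No nonzero $Q\in\Q[t_0,t_1,\eta]$ with $\deg_{t_0}Q<D_0$, $\deg_{t_1}Q<D_1$, and $\deg_\eta Q<T$ vanishes on $\Sigma$.
\end{lem}

\begin{proof}
Suppose that $Q=\sum_{i=1}^lQ_i(t_0,t_1)\eta^{\tau_i}$ vanishes on $\Sigma$, where the $Q_i$ are nonzero, the $\tau_i$ are distinct, and $1\le l\le T$. Put
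\[ R(t_0,t_1)=\det\bigl(Q_i(t_0+j,t_1+j)(\alpha\gamma)^{j\tau_i}\bigr)_{0\le j<l,\ 1\le i\le l}. \]
The top homogeneous part of $R$ is the product of those of the $Q_i$, times the Vandermonde determinant of the distinct numbers $(\alpha\gamma)^{\tau_i}$. Thus $R\ne0$, and
\[ \deg_{t_0}R<500TKS_0,\qquad\deg_{t_1}R<100T^2S_1. \]
Take a point $(t_0,t_1,\eta)\in\Sigma$ with $k_0<S_0$ and $k_1<S_1$. The points $(t_0+j,t_1+j,(\alpha\gamma)^j\eta)$ with $0\le j<l$ also lie in $\Sigma$, so the nonzero vector $(\eta^{\tau_i})_i$ is in the kernel of the matrix defining $R$. Hence
\begin{equation}\label{Rzeros}
R(k_0+kb/q,\ k_1+k/q)=0\qquad(0\le k_0<S_0,\ 0\le k_1<S_1,\ 0\le k<S).
\end{equation}

Let $\mathcal V\subset\Q[t]$ be the span of the polynomials $R(t,t_1)$ with $t_1\in\Q$, and let $\rho=\dim\mathcal V$. By \eqref{params},
\[ 1\le\rho\le100T^2S_1\le S_0/2. \]
By Lagrange interpolation, any $100T^2S_1$ distinct values of $t_1$ suffice to span $\mathcal V$. For $0\le k<S$, let $\mathcal V_k$ be the span of the $R(t,k_1+k/q)$ with $0\le k_1<S_1$. Since $S\le q$, the numbers $k_1+k/q$ are all distinct. Any $100T^2$ of the spaces $\mathcal V_k$ therefore span $\mathcal V$, and so
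\begin{equation}\label{dims}
\sum_{k=0}^{S-1}\dim\mathcal V_k\ge\rho\left\lfloor\frac S{100T^2}\right\rfloor\ge\frac{\rho T^2K}{200}.
\end{equation}

For a basis $g_1,\dots,g_\rho$ of $\mathcal V$, consider
\[ \Omega(t)=\det\bigl(g_i(t+j)\bigr)_{1\le i\le\rho,\ 0\le j<\rho}. \]
It has degree less than $500\rho TKS_0$, and a change of basis multiplies it by a nonzero constant. To see that $\Omega\ne0$, take the $g_i$ monic of distinct degrees $n_i$, and use column operations to replace $g_i(t+j)$ by the $j$th forward difference of $g_i$. The coefficient of $t^{\sum n_i-\rho(\rho-1)/2}$ is then $\det(n_i(n_i-1)\cdots(n_i-j+1))$, a nonzero Vandermonde determinant.

Now choose a basis of $\mathcal V$ containing a basis of $\mathcal V_k$. By \eqref{Rzeros}, $\dim\mathcal V_k$ rows of the determinant vanish at $t=k_0+kb/q$ whenever $0\le k_0\le S_0-\rho$. So $\Omega$ has a zero of multiplicity at least $\dim\mathcal V_k$ at each such point. These points are distinct as $k_0$ and $k$ vary, because $\gcd(b,q)=1$ and $S\le q$. From \eqref{dims} we obtain
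\[ \frac{S_0}2\cdot\frac{\rho T^2K}{200}\le\deg\Omega<500\rho TKS_0, \]
which is false for large $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{logs}]
Suppose that $|\Lambda|<\exp(-T^6KH)=e^{-TW}$. Let $J=TD_0D_1$. Consider the matrix with entries
\[ \binom{qt_0}i\binom{qt_1}j\eta^\tau, \]
whose $J$ rows are indexed by $0\le i<D_0$, $0\le j<D_1$, $0\le\tau<T$, and whose columns are indexed by $(t_0,t_1,\eta)\in\Sigma$. By Lemma \ref{grid} it has rank $J$. Let $\mathcal M$ be a nonsingular $J\times J$ submatrix.

The factor $\beta=\binom{qt_0}i\binom{qt_1}j$ is a nonnegative integer. The numbers $\eta^\tau$ have a common denominator that is at most
\[ \exp(2TS_0A+2TS_1L+TSH)\le e^{9W}. \]
Consequently
\begin{equation}\label{lower}
|\det\mathcal M|\ge e^{-9WJ}.
\end{equation}

For an upper bound, we approximate $\mathcal M$ by a matrix of small rank. We have $0\le t_0\le3S_0$ and $0\le t_1\le3S_1$. Since $\binom{qt}i\le q^it^i/i!\le q^ie^t$ when $qt$ is a nonnegative integer, and $q\le T^{20}$, it follows from \eqref{params} that
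\[ \beta\le q^{D_0+D_1}e^{3S_0+3S_1}\le e^W. \]
By the definition of $\Lambda$,
\[ \eta^\tau=e^{\lambda_0}e^{\lambda_1}e^{\tau k\Lambda},\qquad\text{where }\lambda_0=\tau t_0\log\alpha,\quad\lambda_1=\tau t_1\log\gamma. \]
Here $|\lambda_0|\le3TS_0A\le6W$ and $|\lambda_1|\le3TS_1L\le6W$. Also $|\tau k\Lambda|\le We^{-TW}$, so that $|e^{\tau k\Lambda}-1|\le2e^{-50W}$.

Put $E=A/K$, $M_0=100TKS_0$, and $M_1=100TS_1$. The hypotheses on $\log\alpha$ and $\log\gamma$ give
\[ \frac{e|\lambda_0|}{M_0}\le\frac{9e}{100}Ee^{-E}\le e^{-E/2},\qquad\frac{e|\lambda_1|}{M_1}\le\frac{6e}{100}e^{-L}\le e^{-L/2}, \]
while $EM_0\ge100W$ and $LM_1\ge100W$. Let $p_M(\lambda)=\sum_{a=0}^{M-1}\lambda^a/a!$. For $|\lambda|\le M/2$ we have $|e^\lambda-p_M(\lambda)|\le2(e|\lambda|/M)^M$. Hence
\[ |e^{\lambda_0}-p_{M_0}(\lambda_0)|\le2e^{-50W},\qquad|e^{\lambda_1}-p_{M_1}(\lambda_1)|\le2e^{-50W}. \]
Write $\mathcal M=\mathcal M'+\mathcal M''$, where $\mathcal M'$ has entries $\beta\,p_{M_0}(\lambda_0)p_{M_1}(\lambda_1)$. As $|p_M(\lambda)|\le e^{|\lambda|}$, the estimates above bound the entries of $\mathcal M'$ in absolute value by $e^{13W}$, and those of $\mathcal M''$ by
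\[ e^W\bigl(2e^{-38W}+4e^{-44W}\bigr)\le e^{-36W}. \]

Each row of $\mathcal M'$ lists the values of a polynomial in $t_0,t_1$ of partial degrees less than $D_0+M_0$ and $D_1+M_1$. The rank of $\mathcal M'$ is thus at most
\[ (D_0+M_0)(D_1+M_1)=2(1+T/5)D_0D_1\le J/2. \]
Expand $\det(\mathcal M'+\mathcal M'')$ by multilinearity in the rows. Of the $2^J$ resulting determinants, those with more than $J/2$ rows from $\mathcal M'$ vanish. By \eqref{params} we have $2J\le e^W$, and therefore
\[ |\det\mathcal M|\le2^JJ!\,e^{13WJ/2}e^{-36WJ/2}\le e^{-10WJ}. \]
This contradicts \eqref{lower}.
\end{proof}

\subsection{The case of a large common divisor}

\begin{proof}[Proof of Theorem \ref{boundd}]
Let $d=\gcd(m-1,n-1)$, and suppose that $T=\lfloor d^{1/16}\rfloor$ is at least $\max\{T_0,5\}$. We keep the notation $X,Y,w_0$ of Section \ref{rungesec}. We apply Proposition \ref{logs} with $q=d$, $b=1$, and $\xi=X/Y$, so that $T^{16}\le q\le T^{20}$ and $h(\xi)\le\log Y$.

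If $\log y\ge T^3\log x$, take
\[ \alpha=\frac{x-1}x,\quad\gamma=\frac y{y-1},\quad K=1,\quad A=\log x,\quad L=\log y,\quad H=\log Y. \]
If $\log y<T^3\log x$, take
\[ \alpha=\frac{(x-1)y}{x(y-1)},\quad\gamma=1,\quad K=2T^3,\quad A=K\log x,\quad L=T^3A,\quad H=2T^6\log Y. \]
In both cases $A/K=\log x$ and $|\log\alpha|\le2/x\le3Ae^{-A/K}$. Also $\alpha\gamma\ne1$, because $x\ne y$. The remaining hypotheses are immediate.

By \eqref{approx}, $\Lambda=\log w_0$ lies between $0$ and $Y^{-d}$. In both cases $T^6KH\le4T^{15}\log Y$. The proposition yields $d<4T^{15}$, contrary to $d\ge T^{16}$.
\end{proof}

\subsection{The case of a small base}

The number $\log z_0$ is a linear form in the logarithms of $x$, $x-1$, $y$, and $y/(y-1)$. We combine the first two by a pigeonhole argument modulo powers, of the kind used by Bombieri \cite{bombieri}.

\begin{lem}\label{merge}
Let $x\ge2$, $m\ge1$, and $\nu\ge2$ be integers. There are a divisor $q\ge\sqrt\nu$ of $\nu$, an integer $0\le b<q$ prime to $q$, and positive rationals $\alpha,\theta$ such that
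\[ \frac{x-1}{x^m}=\alpha^b\theta^q,\qquad h(\alpha)\le\frac{2q\log x}{\sqrt\nu}. \]
\end{lem}

\begin{proof}
By the pigeonhole principle there are integers $a_1,a_2$, not both zero, with $|a_i|\le\sqrt\nu$ and $a_1\equiv ma_2\pmod\nu$. Let $g=\gcd(a_1,a_2)$, and extend $\mathbf a=(a_1/g,a_2/g)$ to a basis $\mathbf a,\mathbf a'$ of $\Z^2$. Write $(m,1)=\mu\mathbf a+\mu'\mathbf a'$. Then $\gcd(\mu,\mu')=1$ and $\mu'=\pm(a_1-ma_2)/g$, so $\nu\mid g\mu'$. Thus $q=\gcd(\nu,\mu')$ is prime to $\mu$ and satisfies $q\ge\nu/g\ge\sqrt\nu$.

Let $\alpha$ and $\alpha'$ be the images of $\mathbf a$ and $\mathbf a'$ under the homomorphism $(i,j)\mapsto(x-1)^j/x^i$. Then $(x-1)/x^m=\alpha^\mu(\alpha')^{\mu'}$. This has the required form, with $b$ the residue of $\mu$ modulo $q$. Finally,
\[ h(\alpha)\le\frac{2\sqrt\nu}g\log x\le\frac{2q\log x}{\sqrt\nu}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundn}]
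Put $\nu=n-1$, and suppose that $\nu$ is sufficiently large in terms of $x$. By Lemma \ref{basic},
\[ 0<\log z_0=m\log x-n\log y+\log\frac{y-1}{x-1}<y^{-\nu}. \]
Theorem \ref{baker} gives $\nu\ll\log x\log y\log m$, with an effective absolute constant. Lemma \ref{basic}(i) gives $m-1<\nu\log y/\log2$. If $\log y\le\nu^{3/4}$, these inequalities imply $\nu\ll\nu^{3/4}\log x\log\nu$, which is false for large $\nu$. So $\log y>\nu^{3/4}$.

Take $q,b,\alpha,\theta$ from Lemma \ref{merge}, and put $\gamma=y/(y-1)$ and $\xi=\theta^{-1}y^{-\nu/q}$. Then
\begin{equation}\label{xiq}
z_0=\xi^q\alpha^{-b}\gamma^{-1}.
\end{equation}
We check the hypotheses of Proposition \ref{logs} for
\[ T=\lfloor\nu^{1/16}\rfloor,\qquad A=\frac{2q\log x}{\sqrt\nu},\qquad K=\lceil A\rceil,\qquad L=\log y,\qquad H=\frac{3\nu\log y}q. \]
Since $A\ge2\log2$, we have $A\le K\le2A$, and hence $|\log\alpha|\le A\le3Ae^{-A/K}$. Clearly $h(\gamma)=L$ and $|\log\gamma|\le2e^{-L}$. For large $\nu$,
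\[ T^4K\le4q\nu^{-1/4}\log x\le q\le T^{20},\qquad T^3A\le2\nu^{11/16}\log x\le\nu^{3/4}<L\le H. \]
In particular $h(\alpha)<h(\gamma)$, so $\alpha\gamma\ne1$. Lastly, \eqref{xiq} and Lemma \ref{basic}(iii) give
\[ h(\xi)\le A+\frac{(\nu+3)\log y}q\le H. \]

By \eqref{xiq}, $\Lambda=q^{-1}\log z_0$ lies between $0$ and $y^{-\nu}$. The proposition now shows that
\[ \nu\log y<T^6KH\le12\nu^{7/8}\log x\log y, \]
which is again false for large $\nu$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take a solution of \eqref{eqn} with $d=\gcd(m-1,n-1)>1$. By Theorem \ref{boundd}, $d$ is absolutely bounded. By Theorem \ref{runge}, so is one of $s$ and $x$. If $s$ is bounded, then so is $n=ds+1$. If $x$ is bounded, then $n$ is bounded by Theorem \ref{boundn}. Theorem \ref{bgk} then bounds $x$, $y$, and $m$. All the constants involved are effectively computable. \qed

\section{Goormaghtigh Primes}\label{primesec}

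Theorem \ref{main} shows that a sufficiently large integer is a repunit of odd length at least three in at most one base. For prime powers, no other lengths above two can occur.

\begin{lem}\label{odd}
If $x\ge2$, $m\ge3$, and $(x^m-1)/(x-1)$ is a prime power, then $m$ is odd.
\end{lem}

\begin{proof}
Suppose that $m=2a$ with $a\ge2$. Then
\[ \frac{x^m-1}{x-1}=(1+x+\cdots+x^{a-1})(x^a+1). \]
Both factors exceed $1$ and their greatest common divisor divides $2$, so both are powers of $2$. The second factor shows that $x$ is odd, and the first then shows that $a$ is even. Hence $x^a+1\equiv2\pmod4$, which is impossible for a power of $2$ greater than $2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
Let a prime power $N$ be a repunit of length $m\ge3$ in base $x$ and of length $n\ge3$ in base $y>x$. Then $m>n$, so $(x,y,m,n)$ is a solution of \eqref{eqn}. By Lemma \ref{odd}, both $m$ and $n$ are odd. Theorem \ref{main} gives $N<x^m\le C^C$.
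\end{proof}

\end{document}
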